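\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Rigidity for high order CKN equations]
{Rigidity for high order Caffarelli-Kohn-Nirenberg equations up to the Felli-Schneider curve in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J30, 35B06, 35B50, 26D10}
\keywords{Caffarelli-Kohn-Nirenberg inequalities; Weighted polyharmonic equation; Felli-Schneider curve; Two-point maximum principle}

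\begin{abstract}
Let $\mathscr{L}u=|x|^{-\beta}\mathrm{div}(|x|^\alpha\nabla u)$ and $n=\frac{2(N+\beta)}{2+\beta-\alpha}$. We study positive solutions of the Caffarelli-Kohn-Nirenberg equation of order $2m$,
\[
(-\mathscr{L})^mu=u^{\frac{n+2m}{n-2m}}\quad\mbox{in}\ \R^N\setminus\{0\}.
\]
There is a universal constant $N_0$ such that, for $N\geq N_0$, for every $m<n/2$ and for all admissible $(\alpha,\beta)\neq(0,0)$ on or below the Felli-Schneider curve, every solution which has finite energy or is bounded near the origin is radial and explicit. Above the curve there are nonradial solutions. This extends the rigidity theorem of Dolbeault, Esteban and Loss to all orders in these dimensions. We derive it from a Gidas-Ni-Nirenberg theorem for $\mathscr{L}$, which holds up to the same curve for general cooperative systems with positive nonlinearities.
\end{abstract}

\maketitle

\section{{\bfseries Introduction}}

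\subsection{Motivation}

The first order Caffarelli-Kohn-Nirenberg (CKN) inequality \cite{CKN84} can be written as
\begin{equation}\label{ckn1}
\int_{\R^N}|x|^\alpha|\nabla u|^2\mathrm{d}x\geq S\left(\int_{\R^N}|x|^\beta|u|^{\frac{2(N+\beta)}{N-2+\alpha}}\mathrm{d}x\right)^{\frac{N-2+\alpha}{N+\beta}},\quad u\in C_0^\infty(\R^N),
\end{equation}
where
\begin{equation}\label{par}
N\geq3,\quad \alpha>2-N,\quad \alpha-2<\beta\leq\frac{N}{N-2}\alpha .
\end{equation}
Felli and Schneider \cite{FS03} showed that its extremal functions cannot be radial when $\beta$ exceeds
\[
\beta_{\mathrm{FS}}(\alpha):=-N+\sqrt{N^2+\alpha^2+2(N-2)\alpha},
\]
which is possible only for $\alpha>0$. Dolbeault, Esteban and Loss \cite{DEL16} proved that this curve is the exact threshold. Their result is a \emph{rigidity} theorem. It covers all positive finite energy solutions of the Euler-Lagrange equation, whether or not they minimize.

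Weighted inequalities of higher order go back to Lin \cite{Li86}. For $N\geq5$, Deng and Tian \cite{DT23} found a second-order counterpart of \eqref{ckn1} with explicit radial solutions:
\begin{equation}\label{ckn2}
\int_{\R^N}|x|^{-\beta}|\mathrm{div}(|x|^\alpha\nabla u)|^2\mathrm{d}x\geq \mathcal S\left(\int_{\R^N}|x|^\beta|u|^{\frac{2(N+\beta)}{N-4+2\alpha-\beta}}\mathrm{d}x\right)^{\frac{N-4+2\alpha-\beta}{N+\beta}} .
\end{equation}
They proved symmetry breaking above the same curve, and conjectured that extremal functions are radial on and below it. This conjecture has recently been confirmed in \cite{P26}, using Bochner identities together with the second variation at a minimizer. Rigidity up to the curve is left open there, and it is conjectured in \cite{P26} that every positive finite energy solution in the symmetry region is radial.

Without weights, rigidity is known for all orders \cite{CGS89,Li98,WX99,CLO06}. The tool is the method of moving planes \cite{GNN79,Tr81}, which applies to general nonlinearities and to cooperative systems. With weights, a plane that misses the origin is no longer a symmetry. The classical method handles \eqref{ckn1} for $\alpha\leq0$ (see \cite{CC93}), while the proof in \cite{DEL16} rests on an integral identity tied to one equation of second order. We ask whether a substitute for moving planes can reach the Felli-Schneider curve, and so treat all orders at once.

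\subsection{Problem setup and main results}

Under \eqref{par}, set
\[
\mathscr{L}u:=|x|^{-\beta}\mathrm{div}(|x|^\alpha\nabla u),\qquad k:=\frac{2}{2+\beta-\alpha},\qquad n:=k(N+\beta)\geq N .
\]
For an integer $1\leq m<n/2$, let $a:=\frac{n-2m}{2}$ and $p:=\frac{n+2m}{n-2m}$. We consider classical solutions of
\begin{equation}\label{eq}
(-\mathscr{L})^mu=u^p,\quad u>0\quad\mbox{in}\ \R^N\setminus\{0\}.
\end{equation}
For $m=1$ and $m=2$ these are the Euler-Lagrange equations of \eqref{ckn1} and \eqref{ckn2}. We say that $u$ has \emph{finite energy} if $\int_{\R^N}|x|^\beta u^{p+1}\mathrm{d}x<\infty$.

\begin{theorem}\label{thmmain}
There is a universal constant $N_0$ with the following property. Assume that $N\geq N_0$, that \eqref{par} holds, that $(\alpha,\beta)\neq(0,0)$ and that $\beta\leq\beta_{\mathrm{FS}}(\alpha)$. Let $1\leq m<n/2$, and let $u$ be a solution of \eqref{eq} such that
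\begin{equation}\label{oneend}
|x|^{a/k}u(x)\to0\quad\mbox{as}\ x\to0\quad\mbox{or as}\ |x|\to\infty .
\end{equation}
Then, for some $\lambda>0$,
\begin{equation}\label{bubble}
u(x)=\bigg[k^{-2m}\prod_{j=-m}^{m-1}(n+2j)\bigg]^{\frac{a}{2m}}\left(\frac{\lambda}{1+\lambda^2|x|^{2+\beta-\alpha}}\right)^{a}.
\end{equation}
In particular, this holds if $u$ has finite energy, or if $u$ is bounded near the origin.
\end{theorem}

The restriction on $\beta$ is sharp for every order. The following statement extends the instability argument of \cite{FS03,DT23}.

\begin{theorem}\label{thmsharp}
Let $N\geq3$, $\alpha>0$, $\beta_{\mathrm{FS}}(\alpha)<\beta<\frac{N}{N-2}\alpha$ and $1\leq m<n/2$. Then \eqref{eq} has a nonradial solution of finite energy.
\end{theorem}

\begin{remark}
The case $m=2$ of Theorem \ref{thmmain} proves the rigidity conjecture of \cite{P26} for $N\geq N_0$. The constant $N_0$ does not depend on $m$, $\alpha$ or $\beta$, so in the usual range $N>2m$ only finitely many pairs $(m,N)$ are left out. It is determined by bounds for explicit elementary functions on a compact set, and we have not computed it. Our proof does not cover $N<N_0$.
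\end{remark}

The symmetry in Theorem \ref{thmmain} does not depend on the critical exponent. Let $\Omega$ be $\R^N$ or a ball centered at the origin, and consider
\begin{equation}\label{sys}
-\mathscr{L}u_i=f_i(|x|,u_1,\dots,u_m),\quad u_i>0\quad\mbox{in}\ \Omega\setminus\{0\},\qquad i=1,\dots,m .
\end{equation}
We assume that each $f_i$ is locally Lipschitz on $(0,\infty)\times[0,\infty)^m$, positive on $(0,\infty)^{m+1}$, nonincreasing in $|x|$, and nondecreasing in $u_j$ for $j\neq i$.

If $\Omega$ is a ball, we require that $u_i$ vanishes continuously on $\partial\Omega$. If $\Omega=\R^N$, we require positive $C^2$ functions $\Psi_i$ on some set $\{|x|\geq R_1\}$ such that
\begin{equation}\label{decay}
\Psi_i\to0\ \mbox{ and }\ \frac{u_i}{\Psi_i}\to0\ \mbox{ as }|x|\to\infty,\qquad -\mathscr{L}\Psi_i>\sum_{j}c_{ij}\Psi_j .
\end{equation}
Here $c_{ij}(x)$ is the Lipschitz constant of $f_i(|x|,\cdot)$ in its $j$-th variable on the box $\prod_l[0,u_l(x)]$. This is the usual kind of condition for starting the moving planes at infinity. Nothing is assumed at the origin.

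\begin{theorem}\label{thmgnn}
Let $N,\alpha,\beta$ be as in Theorem \ref{thmmain}. Then the components of every $C^2$ solution of \eqref{sys} satisfying the above conditions are radial and strictly decreasing.
\end{theorem}

\begin{corollary}\label{corle}
Let $N,\alpha,\beta$ be as in Theorem \ref{thmmain}, and let $p_1,p_2>1$ satisfy $\frac1{p_1+1}+\frac1{p_2+1}=\frac{n-2}{n}$. Suppose that $u_1,u_2>0$ solve the weighted Lane-Emden system
\[
-\mathrm{div}(|x|^\alpha\nabla u_1)=|x|^\beta u_2^{p_2},\qquad -\mathrm{div}(|x|^\alpha\nabla u_2)=|x|^\beta u_1^{p_1}\quad\mbox{in}\ \R^N\setminus\{0\},
\]
and that $u_i=o\big(|x|^{-\frac{N+\beta}{p_i+1}}\big)$ at infinity. Then $u_1$ and $u_2$ are radial.
\end{corollary}

\begin{remark}
We describe the idea of the proof. In Euclidean space, the reflection inequalities for all planes at distance at least $\lambda$ from the origin say that
\[
u(x)\leq u(y)\quad\mbox{whenever}\quad |x|^2-|y|^2\geq2\lambda|x-y| .
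\]
This formulation needs no reflections. Since $\mathscr{L}$ is a weighted Laplacian on a cone, one may try to replace $|x-y|$ by the geodesic distance. The obstacle is that, close to the Felli-Schneider curve, the weighted Ricci curvature is negative in the angular directions.

We keep the geodesic distance near the vertex, where the positive radial curvature compensates. Towards infinity we deform it into the chordal distance of $\Sp$, which detects the first eigenvalue $N-1$ in place of the Ricci constant $N-2$. Large $N$ is used to join the two regimes.

This set of pairs is the new ingredient. The other tools are known: mirror coupling is due to Kendall \cite{Ke86} and Cranston \cite{Cr91}, two-point maximum principles are developed in \cite{IL90,AC13}, the simultaneous use of all planes outside a ball appears in \cite{CG96}, and our treatment of the diagonal follows the narrow domain principle of \cite{BN91}.
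\end{remark}

\subsection{Structure of this paper}

Section \ref{sectpairs} constructs the set of pairs. In Section \ref{sectgnn} we slide it by dilations and prove Theorem \ref{thmgnn} and Corollary \ref{corle}. Section \ref{sectclass} contains the proofs of Theorems \ref{thmmain} and \ref{thmsharp}.

\section{{\bfseries A substitute for reflections}}\label{sectpairs}

The change of variable $x\mapsto|x|^{\frac1k-1}x$ turns $k^2\mathscr{L}$ into
\[
L=\partial_r^2+\frac{n-1}{r}\partial_r+\frac{k^2}{r^2}\Delta_{\Sp}.
\]
From now on we work with $L$ and write $x$ for the new variable. Since
\[
4(n-1)k^{-2}=(N+\beta)^2-(N-2+\alpha)^2,
\]
the condition $\beta\leq\beta_{\mathrm{FS}}(\alpha)$ means $n-1\leq k^2(N-1)$. Together with $n\geq N$ it forces $k\geq1$, with equality only for $\alpha=\beta=0$. So our hypotheses read
\begin{equation}\label{fs}
k>1,\qquad N\leq n\leq1+k^2(N-1).
\end{equation}

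Put $b=1/k$. The principal part of $L$ corresponds to the cone metric $g=\mathrm{d}r^2+b^2r^2g_{\Sp}$. Gradients and their lengths are taken with respect to $g$. For a pair $(x,y)$ we write $r=|x|$, $\rho=|y|$, $R=(r+\rho)/2$, and we denote by $\delta\in[0,\pi]$ the angle between $x$ and $y$. Their $g$-distance is
\[
\ell=\sqrt{r^2+\rho^2-2r\rho\cos b\delta}\leq|x-y| .
\]
Define
\[
\D_{\mathrm{geo}}:=\{(x,y):x\neq y,\ r^2-\rho^2\geq2\ell\}.
\]

Let $x,y\neq0$, let $(\xi_j)$ and $(\tilde\xi_j)$ be oppositely oriented $g$-orthonormal bases at $x$ and at $y$, and let $q>0$. We call
\[
\M=L_x+q^2L_y+2q\sum_{j=1}^N(\xi_j\cdot\partial_x)(\tilde\xi_j\cdot\partial_y)
\]
a \emph{coupling at $(x,y)$ with speed $q$}. It is evaluated at this single pair. With $v_j=(\xi_j,q\tilde\xi_j)$, we have $\M\Phi=\sum_jD^2\Phi(v_j,v_j)$ at a critical point of $\Phi$.

\begin{proposition}\label{prop}
There is a universal constant $N_0$ such that, if $N\geq N_0$ and \eqref{fs} holds, there are a relatively closed subset $\D$ of $\{x\neq y\}$ and a constant $C$ with the following properties.
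\begin{itemize}
\item[(a)] $\D_{\mathrm{geo}}\subset\D\subset\{|x|>|y|,\ |x|+|y|\geq2\}$.
\item[(b)] At each $(x,y)\in\D$ with $y\neq0$ there is a coupling with speed $q\geq1$ such that $\M\Phi\leq0$ for every $C^2$ function $\Phi$ whose restriction to $\D$ has a local maximum at $(x,y)$. The inequality is strict if $\nabla\Phi(x,y)\neq0$ and $|x|+|y|>2$.
\item[(c)] This coupling satisfies $\M|x-y|^2\geq2-C|x-y|/|y|$.
\end{itemize}
\end{proposition}

We first describe the coupling used at a smooth boundary point of a set $\{F\geq0\}$, where $F=F(r,\rho,\delta)$, $\delta<\pi$ and $\nabla_xF,\nabla_yF\neq0$. Let $\Pi$ be a two-dimensional subspace containing $x$ and $y$. It contains both gradients. Take
\[
\xi_1=\frac{\nabla_xF}{|\nabla_xF|},\qquad\tilde\xi_1=-\frac{\nabla_yF}{|\nabla_yF|},\qquad q=\frac{|\nabla_xF|}{|\nabla_yF|}.
\]
Complete $\xi_1$ and $\tilde\xi_1$ to oppositely oriented orthonormal bases of $\Pi$. For $j\geq3$ let $\xi_j=\tilde\xi_j=ke_j$, where $(e_j)$ is a Euclidean orthonormal basis of $\Pi^\perp$. Then all $v_j$ are tangent to $\{F=0\}$.

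If $\Phi$ has a local maximum on $\{F\geq0\}$ at $(x,y)$, then $\nabla\Phi=-\mu\nabla F$ with $\mu\geq0$, and $D^2(\Phi+\mu F)\leq0$ on the tangent space. Hence
\begin{equation}\label{lagr}
\M\Phi\leq-\mu\,\M F .
\end{equation}
We therefore need $q\geq1$ and $\M F\geq0$.

To compute $\M F$, set $T_t(z)=\cos(kt/|z|)\,z+|z|\sin(kt/|z|)\,e_3$ for $z\in\Pi\setminus\{0\}$. The definition of $\M$ gives
\begin{equation}\label{MF}
\M F=(n-1)\Big(\frac{F_r}{r}+q^2\frac{F_\rho}{\rho}\Big)+(N-2)\frac{\mathrm{d}^2}{\mathrm{d}t^2}\Big|_{t=0}F(T_tx,T_{qt}y)+\sum_{j=1}^2D^2F(v_j,v_j),
\end{equation}
where $D^2F$ is the matrix of second derivatives in polar coordinates on $\Pi\times\Pi$. The surface $(\Pi\setminus\{0\},g)$ is flat. If its local Cartesian coordinates are used instead, \eqref{MF} holds with $n-2$ in place of $n-1$.

\subsection{The inner region}

\begin{lemma}\label{leminner}
Let $F=\frac12(r^2-\rho^2)-\ell$, and consider a pair with $F=0$, $x\neq y$, $y\neq0$ and $\delta<\pi$. Then $q=1$. If $k=1$ and $n=N$, then $\M F=0$. If \eqref{fs} holds, $R\leq R_0$ and $N-1>80R_0^2$, then $\M F\geq0$, with strict inequality when $r+\rho>2$.
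\end{lemma}

\begin{proof}
Unroll the sector of $\Pi$ between $x$ and $y$ onto the Euclidean plane, with the vertex at the origin. Since $F=0$, we can arrange that
\[
x=(1+\zeta,h),\qquad y=(1-\zeta,h),\qquad \zeta=\ell/2,\qquad 0\leq h\leq R .
\]
The segment $\{(s,h):s\in J\}$, $J=[1-\zeta,1+\zeta]$, misses the vertex, and $h=0$ only if $r+\rho=2$. We have $\nabla_xF=(\zeta,h)$ and $-\nabla_yF=(-\zeta,h)$. So $q=1$, and the two bases are mirror images in the first coordinate. Since $Lr^2=2n$, we get $\M F=-\M\ell$.

The function $\ell$ is affine along $v_1$ and $v_2$, and
\[
\frac{\ell_r}{r}+\frac{\ell_\rho}{\rho}=\Big[\frac{s}{s^2+h^2}\Big]_{1-\zeta}^{1+\zeta}=\int_J\frac{h^2-s^2}{(s^2+h^2)^2}\mathrm{d}s .
\]
The image of the segment under $T_t$ has squared speed
\[
1+t^2\frac{s^2-k^2h^2}{(s^2+h^2)^2}+O(t^4),
\]
and its length is at least $\ell(T_tx,T_ty)$. The Cartesian form of \eqref{MF} now gives
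\begin{equation}\label{ricci}
\M F\geq\int_J\frac{(n-N)s^2+\big(k^2(N-2)-(n-2)\big)h^2}{(s^2+h^2)^2}\mathrm{d}s .
\end{equation}
If $k=1$ and $n=N$, then $L=\Delta$ and $\ell=|x-y|$ is affine along every $v_j$, so $\M F=0$.

Now assume \eqref{fs}. If $h=0$ or $n=N$, the conclusion is clear from \eqref{ricci}. Otherwise the coefficient of $h^2$ is at least $-\frac{n-N}{N-1}$, so it suffices to show that
\begin{equation}\label{hs}
\int_J\frac{h^2\,\mathrm{d}s}{(s^2+h^2)^2}\leq80R_0^2\int_J\frac{s^2\,\mathrm{d}s}{(s^2+h^2)^2}.
\end{equation}
Let $s_0=h/(4R_0)$. Since $1\leq R\leq R_0$, we have $s_0\leq\frac14\min\{1,h\}$. If $J$ meets $(-s_0,s_0)$, then it contains $[s_0,2s_0]$, because $1\in J$. The integral of $(s^2+h^2)^{-2}$ over $(-s_0,s_0)$ is at most four times its integral over $[s_0,2s_0]$. Hence the left side of \eqref{hs} is at most five times the same integral over $J\cap\{|s|\geq s_0\}$. On that set $h^2\leq16R_0^2s^2$, and \eqref{hs} follows.
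\end{proof}

\subsection{The outer region}

Put $\ep=1/R$ and $\eta=\delta/2$. For $R>1$, solving for $r-\rho$ shows that $\D_{\mathrm{geo}}$ is given by $r-\rho\geq2bG_0$, where
\[
G_0=\frac{\sin b\eta}{b\sqrt{1-\ep^2\cos^2b\eta}} .
\]
Fix a smooth concave function $\phi$ on $[0,\infty)$ with $\phi(0)=0$ and $\phi=1$ on $[1,\infty)$. For a number $\ep_0\in(0,\frac14)$ to be chosen, define
\[
G=G_0-(1-\chi)H,\qquad H=\frac{\sin b\eta}{b}-\sin\eta\geq0,\qquad\chi=\phi(\ep^2/\ep_0^2).
\]
Thus $G=G_0$ for $\ep\geq\ep_0$, and $G=\sin\eta$ for $\ep=0$. These functions extend smoothly to $b=0$. In this subsection a prime denotes $\partial_\eta$ and a dot denotes $\ep\partial_\ep=-R\partial_R$. By concavity,
\begin{equation}\label{chi}
\chi\geq\ep^2/\ep_0^2\quad\mbox{and}\quad0\leq\dot\chi\leq2\chi\qquad\mbox{for}\ 0\leq\ep\leq\ep_0 .
\end{equation}
We have $G_0'=(1-\ep^2)\cos b\eta\,(1-\ep^2\cos^2b\eta)^{-3/2}$ and $0\leq H'\leq\cos b\eta$. So for $b<1$, $0<\ep\leq\ep_0$ and $0\leq\eta\leq\frac\pi2$,
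\begin{equation}\label{mono}
\sin\eta\leq G\leq G_0,\qquad0<(\chi-\ep^2)\cos b\eta\leq G'\leq G_0',\qquad\dot G\geq\dot G_0 .
\end{equation}

\begin{lemma}\label{lemouter}
There are universal constants $\ep_0$ and $N_1$ with the following property. Assume \eqref{fs} and $N\geq N_1$, and let $F=\frac12(r-\rho)-bG$. At every pair with $F=0$, $R\geq1/\ep_0$ and $0<\delta<\pi$, the speed $q$ is at least $1$ and is bounded by a universal constant, and $\M F>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the speed.} Put $\sigma=b\ep$, so that $r=R(1+\sigma G)$ and $\rho=R(1-\sigma G)$. At each of the two points we use the frame of $\Pi$ formed by the radial direction and the angular direction pointing away from the other point. These two frames are oppositely oriented. In them,
\[
X:=2\nabla_xF=\Big(1+\sigma\dot G,\ \frac{-\ep G'}{1+\sigma G}\Big),\qquad
Y:=-2\nabla_yF=\Big(1-\sigma\dot G,\ \frac{\ep G'}{1-\sigma G}\Big).
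\]
Since $|\sigma G|,|\sigma\dot G|\leq\frac12$, the speed $q=|X|/|Y|$ is bounded. Moreover
\begin{equation}\label{speed}
|X|^2-|Y|^2=4\sigma\Big(\dot G-\frac{\ep^2G\,G'^2}{(1-\sigma^2G^2)^2}\Big).
\end{equation}
The right side vanishes when $G$ is replaced by $G_0$, by Lemma \ref{leminner}. It is therefore nonnegative by \eqref{mono}, and $q\geq1$.

\smallskip
\emph{Step 2: a formula for $\M F$.} Let $c_1=k/r$ and $c_2=qk/\rho$. The angle $\delta_t$ between $T_tx$ and $T_{qt}y$ satisfies
\[
\cos\delta_t=\cos c_1t\,\cos c_2t\,\cos\delta+\sin c_1t\,\sin c_2t .
\]
Its first derivative at $t=0$ vanishes, and its second derivative is $(c_1-c_2)^2\cot2\eta-2c_1c_2\tan\eta$. So \eqref{MF} becomes
\begin{equation}\label{three}
\frac{\M F}{qk\ep^2}=b^2(n-1)I_1+(N-2)I_2+I_3,
\end{equation}
where, with $\tau=q\frac{1+\sigma G}{1-\sigma G}$,
\begin{align*}
I_1&=\frac1{2\sigma}\bigg(\frac{1+\sigma\dot G}{q(1+\sigma G)}-\frac{q(1-\sigma\dot G)}{1-\sigma G}\bigg),\\
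I_2&=\frac{G'}{1-\sigma^2G^2}\Big(\tan\eta-\frac{(\tau-1)^2}{2\tau}\cot2\eta\Big),\\
I_3&=-\sum_{j=1}^2\Big(b^2A_j^2(\ddot G+\dot G)-2bA_jB_j\dot G'+B_j^2G''\Big).
\end{align*}
Here $A_j=q^{-1/2}\mathrm{d}R(v_j)$ and $B_j=q^{-1/2}bR\,\mathrm{d}\eta(v_j)$. Explicitly, $\xi_1=X/|X|$ and $\tilde\xi_1=Y/|Y|$, the vectors $\xi_2$ and $\tilde\xi_2$ are their images under $(z_1,z_2)\mapsto(-z_2,z_1)$, and
\[
A_j=\frac12\big(q^{-1/2}\xi_{j,1}+q^{1/2}\tilde\xi_{j,1}\big),\qquad
B_j=\frac12\bigg(\frac{q^{-1/2}\xi_{j,2}}{1+\sigma G}+\frac{q^{1/2}\tilde\xi_{j,2}}{1-\sigma G}\bigg).
\]

The functions $I_1,I_2,I_3$ do not depend on $N$ or $n$. They have four further properties.
\begin{itemize}
\item[(i)] $I_1$, $I_2\cos\eta$ and $I_3$ are smooth for $0\leq b\leq1$, $|\ep|\leq\frac14$, $0\leq\eta\leq\frac\pi2$. Indeed, the bracket in $I_1$ vanishes at $\sigma=0$ when $\sigma$ is regarded as an independent variable, and $\tau=1$ at $\eta=0$.
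\item[(ii)] They are even in $\ep$, because $\ep\mapsto-\ep$ interchanges $X$ and $Y$ and inverts $q$ and $\tau$.
\item[(iii)] They vanish at $\eta=0$, because $G$ is odd in $\eta$, and $q=1$ and $A_2=B_1=0$ there.
\item[(iv)] $I_1+I_2=I_1+I_3=0$ at $b=1$. Indeed $G=G_0$ there, so $F$ is a positive smooth multiple of the function in Lemma \ref{leminner}. As the $v_j$ are tangent to $\{F=0\}$, that lemma gives $(N-1)I_1+(N-2)I_2+I_3=0$, and this holds for every $N$.
\end{itemize}

\smallskip
\emph{Step 3: the choice of $\ep_0$.} The functions $I_1$ and $I_2$ involve the cut-off only through $\chi$ and $\dot\chi$. In this step we regard $\chi\in[0,1]$ and $\dot\chi\in[0,2]$ as independent variables, with $\dot G=\dot G_0+\dot\chi H$. Properties (i)--(iv) persist for $I_1$ and $I_2$, and all bounds become independent of $\ep_0$.

By \eqref{speed}, $(q-1)/\sigma\to2\dot G$ as $\ep\to0$. So at $\ep=0$ we have $G=\sin\eta+\chi H$, $\dot G=\dot\chi H$, $I_1=-G-\dot G$ and $I_2=G'\tan\eta$. Taylor's formula and (i)--(iv) give
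\begin{align}
I_1&=-\sin\eta-(\chi+\dot\chi)H+O(\ep^2\eta),\label{I1}\\
(I_1+I_2)\cos\eta&=\chi H'\sin\eta-(\chi+\dot\chi)H\cos\eta+(1-b)\ep^2\eta\,E,\label{I12}
\end{align}
where $E$ is a continuous function of $(b,\ep,\eta,\chi,\dot\chi)$ on the compact box above.

We compute $E$ at $\eta=0$. Let $\kappa=(1-\ep^2)^{-1/2}$. Since $H=O(\eta^3)$, we have $G=\kappa\eta+O(\eta^3)$ and $\dot G=\ep^2\kappa^3\eta+O(\eta^3)$. By \eqref{speed}, $q=1+O(\sigma\eta^3)$, and so $\tau=1+2\sigma\kappa\eta+O(\eta^2)$. Therefore
\[
I_1=(\ep^2\kappa^3-\kappa)\eta+o(\eta),\qquad I_2=(\kappa-b^2\ep^2\kappa^3)\eta+o(\eta),
\]
and $E=(1+b)\kappa^3\geq1$ at $\eta=0$. By compactness there is a universal $\eta_0>0$ such that $E\geq\frac12$ for $\eta\leq\eta_0$.

Next consider the continuous function
\[
Q(b,\eta)=\frac{H'\sin\eta-3H\cos\eta}{1-b}\quad\mbox{on}\ [0,1]\times[0,\tfrac\pi2].
\]
The classical expansion of $\sin b\eta$ in powers of $\sin\eta$ reads
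\[
H=\sum_{i\geq1}\frac{(1-b^2)(9-b^2)\cdots((2i-1)^2-b^2)}{(2i+1)!}\sin^{2i+1}\eta .
\]
All its coefficients are nonnegative, so $Q\geq\frac2{15}\sin^5\eta\cos\eta$. Also $Q(b,\frac\pi2)\geq1$, because $\cos\frac{b\pi}2\geq1-b$. Hence $Q\geq0$, and $Q$ has a positive minimum on $[0,1]\times[\eta_0,\frac\pi2]$.

We can now fix a universal $\ep_0$ so small that $\ep_0^{-2}Q+\eta E\geq\eta/2$ everywhere and that, by \eqref{I1}, $I_1\leq0$ for $\ep\leq\ep_0$. From \eqref{chi} and \eqref{I12} we obtain
\begin{equation}\label{gain}
I_1+I_2\geq\tfrac12(1-b)\ep^2\eta\qquad\mbox{for}\ 0<\ep\leq\ep_0,\ 0<\eta<\tfrac\pi2 .
\end{equation}

\smallskip
\emph{Step 4: the choice of $N_1$.} With $\ep_0$ fixed, $I_1+I_3$ is a smooth function of $(b,\ep,\eta)$ which is even in $\ep$ and vanishes at $b=1$ and at $\eta=0$. It also vanishes at $\ep=0$. Indeed, there $G=\sin\eta$, the dotted terms are zero, $B_1=0$ and $B_2=1$, so $I_1=-\sin\eta$ and $I_3=\sin\eta$. Hence
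\[
|I_1+I_3|\leq C_1(1-b)\ep^2\eta
\]
with a universal constant $C_1$. The Felli-Schneider condition says that $b^2(n-1)\leq N-1$. Since $I_1\leq0$, \eqref{three} and \eqref{gain} give
\[
\frac{\M F}{qk\ep^2}\geq(N-2)(I_1+I_2)+(I_1+I_3)\geq\Big(\frac{N-2}2-C_1\Big)(1-b)\ep^2\eta .
\]
Any $N_1>2C_1+2$ has the required property.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Let $R_0=1/\ep_0$, take $N_0>\max\{N_1,80R_0^2+1\}$, and set
\[
\D=\D_{\mathrm{geo}}\cup\{x\neq y,\ R\geq R_0,\ r-\rho\geq2bG\}.
\]
Property (a) follows from $\ell\geq r-\rho$ and $G\geq\sin\eta$. Locally, $\D$ is the set $\{F\geq0\}$, with $F$ from Lemma \ref{leminner} if $R<R_0$ and from Lemma \ref{lemouter} if $R\geq R_0$. At boundary points with $\delta<\pi$, (b) follows from these lemmas and \eqref{lagr}.

At the remaining points we take any coupling with $q=1$. It suffices to show that $\nabla\Phi=0$ and $D^2\Phi\leq0$ there. This is clear at interior points. At a boundary point with $\delta=\pi$ we have $F_\delta<0$, by $b<1$ and \eqref{mono}. Along the line in a direction $v$,
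\[
F=d_1(v)t+d_2(v)|t|+o(t),
\]
where $d_1$ is linear and depends only on the radial components of $v$, and $d_2$ is a nonzero seminorm of the angular components. For $v$ in the nonempty open set $\{d_2>|d_1|\}$, both half-lines enter $\D$, so $\nabla\Phi=0$. For $v$ in the dense set $\{d_2>0\}$, at least one half-line enters $\D$, so $D^2\Phi\leq0$.

For (c), note that $q$ is bounded and that the first order coefficients of $L$ in the standard coordinates of $\R^N$ are $O(1/r)$. Thus
\[
\M|x-y|^2=2\sum_j|\xi_j-q\tilde\xi_j|^2+O(|x-y|/|y|),
\]
with Euclidean norms. The matrices with columns $\xi_j$ and $q\tilde\xi_j$ have determinants of opposite signs, so the segment joining them contains a singular matrix. The smallest singular value of the first matrix is $1$. Hence the sum is at least $1$.
\qed

\section{{\bfseries Symmetry for cooperative systems}}\label{sectgnn}

\subsection{Proof of Theorem \ref{thmgnn}}

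The hypotheses are preserved by the change of variable of Section \ref{sectpairs} and by dilations. So we may replace $\mathscr{L}$ by $L$. Define
\begin{gather*}
w_i(x,y)=u_i(x)-u_i(y),\qquad\D_\lambda=\{(x,y)\in\lambda\D:x\in\overline\Omega,\ y\neq0\},\\
M(\lambda)=\max_i\sup_{\D_\lambda}w_i^+,
\end{gather*}
with $M(\lambda)=0$ if $\D_\lambda$ is empty. This number is finite because $|x|>\lambda$ on $\D_\lambda$. By homogeneity, Proposition \ref{prop} provides couplings on $\lambda\D$.

Since $q\geq1$, $f_i>0$ and $|x|>|y|$, at every pair in $\D_\lambda$ with $x\in\Omega$ we have
\begin{equation}\label{Mw}
\M w_i=q^2f_i(|y|,u(y))-f_i(|x|,u(x))\geq f_i(|x|,u(y))-f_i(|x|,u(x)).
\end{equation}
If $w_i\geq0$, replacing each $u_j(y)$ by $\min\{u_j(x),u_j(y)\}$ can only decrease the right side. Therefore
\begin{equation}\label{Mw2}
\M w_i\geq-\sum_jc_{ij}(x)w_j^+\qquad\mbox{where}\ w_i\geq0 .
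\end{equation}

We also need that, for small $t>0$,
\begin{equation}\label{mean}
\liminf_{y\to0}u_i(y)\geq\frac1{|\Sp|}\int_{\Sp}u_i(t\omega)\,\mathrm{d}\omega>0 .
\end{equation}
To see this, approximate $u_i$ on $\{|y|=t\}$ uniformly from below by a finite sum of spherical harmonics. Let $h$ be its bounded $L$-harmonic extension to the ball, so that $h(0)$ is its mean. The maximum principle gives $u_i+\epsilon|y|^{2-n}\geq h$ for every $\epsilon>0$, and \eqref{mean} follows.

\smallskip
\emph{Step 1: starting.} We claim that $M(\lambda)=0$ for large $\lambda$, and that there is $R_2$, independent of $\lambda$, such that
\begin{equation}\label{far}
w_i\leq\tfrac12M(\lambda)\quad\mbox{on}\ \D_\lambda\cap\{|x|\geq R_2\}.
\end{equation}
If $\Omega$ is a ball this is clear, with $R_2$ its radius.

Let $\Omega=\R^N$. By \eqref{mean} we can enlarge $R_1$ so that $w_i<0$ when $|x|\geq R_1$ and $|y|\leq1$. Let $\theta$ be the supremum of $w_i/\Psi_i(x)$ over $i$ and over $\D_\lambda\cap\{|x|\geq R_1\}$. If $\theta>0$, it is attained, since $u_i/\Psi_i\to0$ at infinity and $w_i=0$ on the diagonal. At a maximum point with $|x|>R_1$, Proposition \ref{prop}(b), \eqref{Mw2} and \eqref{decay} would give
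\[
0\geq\M(w_i-\theta\Psi_i)\geq\theta\Big(-L\Psi_i-\sum_jc_{ij}\Psi_j\Big)>0 .
\]
So a positive maximum is attained at $|x|=R_1$. This shows that $M(\lambda)=0$ for $\lambda\geq R_1$, and that $\theta\leq CM(\lambda)$ for all $\lambda$. As $\Psi_i\to0$, \eqref{far} follows.

\smallskip
We now suppose, for a contradiction, that $M(\lambda)>0$ for some $\lambda$. After a dilation, $\sup\{\lambda:M(\lambda)>0\}=1$. By continuity of the $u_i$, we have $M(1)=0$.

\smallskip
\emph{Step 2: staying away from the diagonal.} We claim that there is $\epsilon>0$ such that, whenever $\lambda\geq\frac12$ and $M=M(\lambda)>0$, some $w_i$ is positive at a pair in $\D_\lambda$ with $|x|\leq R_2$ and $|x-y|\geq\epsilon$.

Suppose this fails for some $\epsilon<\frac14$. Maximize
\[
\Phi=w_i+\frac{M}{4\epsilon^2}|x-y|^2
\]
over $i$ and over the closure of $\D_\lambda\cap\{|x|\leq R_2,\ |x-y|\leq\epsilon\}$. On this set $|y|\geq\frac14$. The maximum is at least $M$, so $w_i\geq\frac34M$ at a maximum point. Hence $|x|<R_2$ and $0<|x-y|<\epsilon$ there. Proposition \ref{prop}(b), (c) and \eqref{Mw2} give
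\[
0\geq\M\Phi\geq-CM+\frac{M}{4\epsilon^2}(2-C\epsilon),
\]
with $C$ independent of $\lambda$ and $\epsilon$. This is false for small $\epsilon$, and the claim follows.

Let $\lambda\to1$ along a sequence with $M(\lambda)>0$, and pass to a limit of the pairs just found. For some $i$, one of the following holds.
\begin{itemize}
\item[(A)] There is $x_0\in\overline\Omega$ with $|x_0|\geq2$ and $u_i(x_0)\geq\liminf_{y\to0}u_i(y)$.
\item[(B)] The set $Z=\{(x,y)\in\D_1:w_i(x,y)=0\}$ is not empty.
\end{itemize}
By positivity and \eqref{mean}, the points $x_0$ and $x$ here lie in $\Omega$.

\smallskip
\emph{Step 3: $\partial_ru_i<0$ in $\Omega\cap\{|x|>1\}$.} Since $\ell\leq|x-y|$, we have $(x+te,x)\in\D_{\mathrm{geo}}$ whenever $t>0$, $|e|=1$ and $x\cdot e>1$. Hence $\partial_eu_i(x)\leq0$ whenever $x\cdot e>1$.

Suppose that $\partial_ru_i(x_0)=0$ with $|x_0|>1$. Varying $e$ near $x_0/|x_0|$ gives $\nabla u_i(x_0)=0$. For these $e$, the function $\partial_eu_i$ then has a local maximum at $x_0$. So $D^2u_i(x_0)=0$, which contradicts $-Lu_i>0$.

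\smallskip
\emph{Step 4: (A) is impossible.} For small $y$, let $\delta$ be the angle between $y$ and $x_0$, and put
\[
r=|x_0|-|y|\cos b\delta+K|y|^2,\qquad x=rx_0/|x_0| .
\]
We have $\ell=r-|y|\cos b\delta+O(|y|^2)$ and $r^2-2r\geq2(r-2)$. So $(x,y)\in\D_{\mathrm{geo}}$ for a suitable fixed $K$ and all small $y$. Therefore
\[
u_i(y)\geq u_i(x)=u_i(x_0)+|\partial_ru_i(x_0)|\,|y|\cos b\delta+O(|y|^2).
\]
Since $b<1$, the mean of $\cos b\delta$ over the sphere exceeds that of $\cos\delta$, which is zero. By Step 3, the mean of $u_i$ over a small sphere exceeds $u_i(x_0)$. This contradicts \eqref{mean}.

\smallskip
\emph{Step 5: (B) is impossible.} At a point of $Z$, the function $w_i$ has a maximum on $\D_1$. There $\nabla w_i\neq0$ by Step 3, and $\M w_i\geq0$ by \eqref{Mw2}. Proposition \ref{prop}(b) gives $|x|+|y|=2$ on $Z$. Since (A) is impossible, $r_0=\sup_Z|x|$ belongs to $(1,2)$ and is attained.

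We finish with Hopf's argument. For small $d>0$ consider the compact set
\[
\mathcal N=\D_1\cap\big\{\big||x|-r_0\big|\leq d,\ \big||y|-(2-r_0)\big|\leq2d\big\},
\]
and let $\mathcal N'$ be the part where one of the two inequalities is an equality. Since all $w_j\leq0$, \eqref{Mw} gives $\M w_i\geq-C|w_i|$ on $\mathcal N$. Let $\psi=e^{K(|x|-r_0)}-1$ with $K^2>C$, so that $L\psi\geq K^2(\psi+1)$.

On $Z\cap\mathcal N'$ we have $|x|=r_0-d$, and so $\psi<0$. Hence $w_i+\epsilon\psi<0$ on $\mathcal N'$ for small $\epsilon>0$. This function vanishes at a point of $Z$ with $|x|=r_0$, so it has a nonnegative maximum in $\mathcal N\setminus\mathcal N'$. At the maximum point $|w_i|\leq\epsilon\psi$, and
\[
0\geq\M(w_i+\epsilon\psi)\geq-C\epsilon\psi+\epsilon K^2(\psi+1)>0,
\]
a contradiction.

\smallskip
Thus $M(\lambda)=0$ for every $\lambda>0$. Each pair with $|x|>|y|$ belongs to $\lambda\D_{\mathrm{geo}}$ for small $\lambda$. So $u_i(x)\leq u_i(y)$ whenever $|x|>|y|$, and $u_i$ is radial by continuity. Step 3 now applies at every scale and gives $\partial_ru_i<0$.
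\qed

\subsection{Proof of Corollary \ref{corle}}

In the new variable take $\Psi_i=r^{-s_i}$ with $s_i=\frac{n}{p_i+1}$. Then $s_1+s_2=n-2$, so $-L\Psi_1=s_1s_2\Psi_2^{p_2}$ and $-L\Psi_2=s_1s_2\Psi_1^{p_1}$. We have $c_{11}=c_{22}=0$, $c_{12}=o(\Psi_2^{p_2-1})$ and $c_{21}=o(\Psi_1^{p_1-1})$. Hence \eqref{decay} holds for large $R_1$, and Theorem \ref{thmgnn} applies.
\qed

\section{{\bfseries Classification of positive solutions}}\label{sectclass}

In the variable of Section \ref{sectpairs}, write $u=k^{-a}r^{-a}\varphi(t,\omega)$ with $t=\ln r$ and $\omega\in\Sp$. Let
\[
\nu=\frac{n-2}2,\qquad B=\sqrt{\nu^2-k^2\Delta_{\Sp}},\qquad\gamma_j=m-1-2j,\qquad P_j=B^2-(\partial_t+\gamma_j)^2 .
\]
Then $-L(r^{-a-2j}\psi)=r^{-a-2j-2}P_j\psi$ for $0\leq j\leq m-1$. The set $\{\gamma_j\}$ is symmetric about zero, so \eqref{eq} becomes
\begin{equation}\label{cyl}
P\varphi=\varphi^p\ \mbox{ on }\R\times\Sp,\qquad P=\prod_{j=0}^{m-1}P_j=\prod_{j=0}^{m-1}\big((B+\gamma_j)^2-\partial_t^2\big).
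\end{equation}
Since $|\gamma_j|<\nu$, each $P_j$ is a second-order elliptic operator with a positive constant term. Its inverse has a positive integrable kernel which decays exponentially along the cylinder.

Condition \eqref{oneend} says that $\varphi\to0$ at one end. It holds if $u$ is bounded near the origin. If $u$ has finite energy, then $\varphi\in L^{p+1}$, and the $L^{n/2m}$ norm of the potential $\varphi^{p-1}$ on $\{|t-T|<1\}$ tends to zero as $|T|\to\infty$. As $n\geq N$, interior estimates and the standard bootstrap give $\varphi\to0$ at both ends (see \cite{Li04} for the borderline case $n=N$).

The next two lemmas need only \eqref{par}.

\begin{lemma}\label{lemrep}
Every positive solution of \eqref{cyl} satisfies
\[
\sup_T\int_{\{|t-T|<1\}}\varphi^p<\infty\quad\mbox{and}\quad\varphi=P^{-1}\varphi^p .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a translate of a fixed cut-off function of $t$, and let $K$ be an integer with $(K-2m)p\geq K$. Then
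\[
\int\varphi^p\zeta^K=\int\varphi\,P\zeta^K\leq C\int\varphi\,\zeta^{K-2m}\leq C\Big(\int\varphi^p\zeta^K\Big)^{1/p}.
\]
This gives the first claim. Hence $\varphi-P^{-1}\varphi^p$ is well defined and uniformly locally integrable. Each of its spherical harmonic components solves a constant coefficient equation whose characteristic roots are real and nonzero. So each component vanishes.
\end{proof}

On functions of $t$ alone, $P=\prod_c(c^2-\partial_t^2)$, where $c$ runs over $a,a+2,\dots,a+2m-2$. The identity
\begin{equation}\label{cosh}
(c^2-\partial_t^2)(\cosh t)^{-c}=c(c+1)(\cosh t)^{-c-2}
\end{equation}
shows that
\[
W(t)=[a(a+1)\cdots(a+2m-1)]^{\frac a{2m}}(\cosh t)^{-a}
\]
solves \eqref{cyl}. Its translates correspond to the functions \eqref{bubble}. The following uniqueness statement uses standard devices. Sign changes are also counted in \cite{Ko26}, which treats the unweighted equation. We include a proof because $n$ need not be an integer.

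\begin{lemma}\label{lemrad}
If $\varphi=\varphi(t)>0$ solves \eqref{cyl} and $\varphi(+\infty)=0$, then $\varphi$ is a translate of $W$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemrep}, $\varphi=\mathcal K*\varphi^p$, where $\mathcal K$ is the convolution of the functions $e^{-c|t|}/(2c)$. This kernel is even, and strictly decreasing for $t>0$. The same lemma shows that $\varphi$ and its derivatives up to order $2m$ are bounded.

We first prove that $\varphi(-\infty)=0$, by moving planes in integral form \cite{CLO06}. For $t>T$ let $z_T(t)=\varphi(t)-\varphi(2T-t)$. Then
\[
z_T(t)=\int_T^\infty\big(\mathcal K(t-s)-\mathcal K(t+s-2T)\big)\big(\varphi(s)^p-\varphi(2T-s)^p\big)\mathrm{d}s,
\]
and the first factor is positive. Hence
\[
\|z_T^+\|_\infty\leq\|z_T^+\|_\infty\sup_t\int_{\{z_T>0\}}\mathcal K(t-s)\,p\,\varphi(s)^{p-1}\mathrm{d}s .
\]
The supremum is less than $1$ for large $T$. If $z_{T_0}\leq0$ and $z_{T_0}\not\equiv0$, then $z_{T_0}<0$, so the supremum is also less than $1$ for $T$ near $T_0$. It follows that $\varphi$ is either symmetric about some point or nonincreasing on $\R$.

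In the second case $\varphi(-\infty)=l>0$, with $l^{p-1}=\prod_cc^2$. Multiplying the equation by $\varphi'$ and integrating gives $\frac12l^{p+1}=\frac1{p+1}l^{p+1}$, which is false. So $\varphi$ tends to zero at both ends. It does so exponentially, because zero is a hyperbolic equilibrium.

By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL55}, if $V\in L^1(\R)$, then every nontrivial solution of $P\psi=V\psi$ is asymptotic at each end to a nonzero multiple of one of the functions $e^{\pm ct}$. Applied to $\varphi$, this shows that $v(r)=r^{-a}\varphi(\ln r)$ has a finite limit at $r=0$. The limit is positive, since $\varphi=\mathcal K*\varphi^p$ is bounded below by a positive multiple of $e^{-a|t|}$.

Choose a translate $\widetilde W$ of $W$ such that $U=r^{-a}\widetilde W(\ln r)$ has the same limit at $r=0$. Suppose that $z=v-U$ is not identically zero. Levinson's theorem, applied to $\varphi-\widetilde W$, shows that the number $S(z)$ of sign changes of $z$ on $(0,\infty)$ is finite.

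Let $z_j=(-L)^jz$. For $j<m$ we have $z_j=O(r^{-a-2j})$ and $z_j'=O(r^{-a-2j-1})$. So $z_j\to0$ at infinity and $r^{n-1}z_j'\to0$ at the origin. Since $(r^{n-1}z_j')'=-r^{n-1}z_{j+1}$, Rolle's theorem gives $S(z_j)\leq S(z_j')\leq S(z_{j+1})$. Since also $z(0)=0$, it gives $S(z)+1\leq S(z')$. But $z_m=v^p-U^p$ has the sign of $z$. Hence $S(z)+1\leq S(z)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmmain}}

Equation \eqref{cyl} is invariant under $t\mapsto-t$, so we may assume that $\varphi\to0$ as $t\to+\infty$. Let $u_0=r^{-a}\varphi$ and $u_j=(-L)^ju_0$. By Lemma \ref{lemrep},
\[
u_j=r^{-a-2j}P_j^{-1}\cdots P_{m-1}^{-1}\varphi^p,\qquad0\leq j\leq m-1 .
\]
So $u_j>0$, and $u_j=o(r^{-a-2j})$ at infinity. These functions solve the cooperative system
\[
-Lu_j=u_{j+1}\quad(0\leq j<m-1),\qquad-Lu_{m-1}=u_0^p .
\]

Take $\Psi_j=\epsilon^jr^{-a-2j}$, so that $-L\Psi_j=(\nu^2-\gamma_j^2)r^{-2}\Psi_j$. For small $\epsilon$ we have $-L\Psi_j>\Psi_{j+1}$ for $j<m-1$. Since $u_0^{p-1}=o(r^{-2m})$, we also have $-L\Psi_{m-1}>pu_0^{p-1}\Psi_0$ for large $r$. Thus \eqref{decay} holds. By Theorem \ref{thmgnn}, $\varphi$ depends only on $t$, and Lemma \ref{lemrad} gives \eqref{bubble}.
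\qed

\subsection{Proof of Theorem \ref{thmsharp}}

Here $n>N$ and $k^2(N-1)<n-1$. The form $\langle P\varphi,\varphi\rangle$ is equivalent to the squared norm of $H^m(\R\times\Sp)$. The embedding of this space into $L^{p+1}$ is locally compact because $n>N$. By concentration-compactness with respect to translations in $t$ \cite{Lio84}, the quotient
\[
\frac{\langle P\varphi,\varphi\rangle}{\|\varphi\|_{p+1}^2}
\]
has a minimizer. We normalize it so that $P\varphi=|\varphi|^{p-1}\varphi$. The minimum is then $\|\varphi\|_{p+1}^{p-1}$.

If $\varphi$ changed sign, then $\tilde\varphi=P^{-1}|\varphi|^p>|\varphi|$. By H\"older's inequality, the quotient of $\tilde\varphi$ would be at most $\|\varphi\|_{p+1}^p/\|\tilde\varphi\|_{p+1}$, which is below the minimum. So we may assume $\varphi>0$, and $\varphi$ gives a finite energy solution of \eqref{eq}.

Suppose that this solution is radial. By Lemma \ref{lemrad} we may take $\varphi=W$. Let $\psi=(\cosh t)^{-a-1}$. By \eqref{cosh},
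\[
\prod_j\big((\nu+1+\gamma_j)^2-\partial_t^2\big)\psi=pW^{p-1}\psi .
\]
On $\psi(t)\omega_1$, the operator $B$ acts as multiplication by $\sqrt{\nu^2+k^2(N-1)}$. This number lies in $(\nu,\nu+1)$, because $(\nu+1)^2=\nu^2+n-1$. The Fourier symbol of $P$ in \eqref{cyl} is strictly increasing in $B\geq\nu$. Therefore
\[
\langle P(\psi\omega_1),\psi\omega_1\rangle<p\int W^{p-1}(\psi\omega_1)^2 .
\]
Since $\int W^p\psi\omega_1=0$, the second variation of the quotient at $W$ is negative in the direction $\psi\omega_1$. This contradicts minimality, so the solution is nonradial.
\qed

\end{document}
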